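\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}{{:}Z^2{:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Explosion of the renormalized quadratic\\ stochastic wave equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the wave equation $\partial_t^2u+(1-\Delta)u=u^2-\infty+\lambda\xi$ on the three-dimensional torus, where $\xi$ is space-time white noise and $-\infty$ stands for Wick renormalization. Gubinelli, Koch, and Oh solved this equation locally in time. We prove that it is not globally well posed: for every initial condition and every $\lambda>0$, the solution explodes before a small time $t$ with probability at least $\exp\{-C/(\lambda^2t^4)\}$. For zero initial data we show that this order is sharp, and that the lifespan is of exact order $(\lambda^2\log\lambda)^{-1/4}$ as $\lambda\to\infty$. When damping is added, as in the hyperbolic $\Phi^3_3$ model without taming, we prove that explosion is almost sure and that the lifespan has an exponential tail. All of the bounds are uniform as the ultraviolet cutoff is removed.
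\end{abstract}

\section{Introduction}

This paper asks whether the solution of a singular stochastic wave equation can explode. A simple example shows where the difficulty lies.

Give $\T^3:=(\R/2\pi\Z)^3$ total mass one, and consider the equation
\begin{equation}\label{toy}
\partial_t^2u+(1-\Delta)u=u^2+\lambda\xi\qquad\text{on }(0,\infty)\times\T^3 .
\end{equation}
When $\lambda=0$, small solutions stay small forever. Suppose next that $\lambda>0$, and that $\xi$ is smooth in space, with a spatial average $\dot\beta$ that is white in time. By Jensen's inequality, the average $X(t):=\int u(t,x)\,\d x$ satisfies
\begin{equation}\label{jensen}
X''+X\ge X^2+\lambda\dot\beta ,
\end{equation}
and a large enough fluctuation of $\beta$ sends $X$ to infinity. Arguments of this kind go back to Kaplan \cite{Kaplan} and, for waves, to Glassey \cite{Glassey}.

If $\xi$ is space-time white noise, then $u$ is a distribution of regularity below $-1/2$, and $u^2$ has to be replaced by $u^2-\infty$. The non-linearity is no longer bounded below, and \eqref{jensen} says nothing.

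Renormalized wave equations now have a substantial theory; see, for example, Bringmann et al \cite{BDNY}, Deya \cite{Deya}, Gubinelli, Koch, and Oh \cite{GKO1,GKO2}, Gubinelli et al \cite{GKOT}, Oh and Okamoto \cite{OO}, and Oh, Okamoto, and Tolomeo \cite{OOT}. That theory gives local solutions, and it gives global ones for certain equations that are defocusing or are tamed by an extra term. Explosion has been studied for random equations that need no renormalization; see Bonder and Groisman \cite{BG}, Bringmann \cite{Bringmann}, Chow \cite{Chow}, Foondun and Nualart \cite{FN}, and Oh, Okamoto, and Pocovnicu \cite{OOP}. The closest result is that of Li et al \cite[Proposition 1.1]{LLLOT}. They use test functions and the stationarity of the noise to prove almost-sure explosion for \eqref{toy} on $\T^2$, with a correlated Gaussian noise for which $u$ is a function. Their proof relies on the sign of $u^2$. To our knowledge, it has been open whether the renormalized solutions of \cite{GKO2} exist for all time.

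We answer this question, and we allow damping as well. Fix $\gamma\in[0,1)$ and non-random $(u_0,u_1)\in H^\varsigma(\T^3)\times H^{\varsigma-1}(\T^3)$, where $\varsigma>1/4$. Let $\xi$ be space-time white noise, let $\pi_N$ project onto the frequencies $|n|\le N$, and consider
\begin{equation}\label{SWE}\left[\begin{aligned}
&\partial_t^2u_N+2\gamma\partial_tu_N+(1-\Delta)u_N=u_N^2-\sigma_N(t)+\lambda\pi_N\xi,\\
&(u_N,\partial_tu_N)|_{t=0}=(u_0,u_1).
\end{aligned}\right.\end{equation}
Here $\sigma_N(t):=\E[Z_N(t,x)^2]$, where $Z_N$ solves the linear equation with force $\lambda\pi_N\xi$ and zero data. For fixed $t>0$, $\sigma_N(t)$ grows linearly in $N$. For each $N$, classical local theory gives a maximal solution, path by path, on an interval $[0,T_N)$. Define
\[
T_\infty:=\liminf_{N\to\infty}T_N .
\]
When $\gamma=0$, $\lambda=1$, and $\varsigma<1/2$, \eqref{SWE} is the equation of \cite[Theorem 1.1]{GKO2}, up to the change of sign $u\mapsto-u$. That theorem constructs the renormalized solution as the almost-sure limit of $u_N$ on $[0,\tau]$, for a random time $\tau>0$. Every such $\tau$ satisfies $\tau\le T_\infty$. Thus there is no global solution on the event $\{T_\infty<\infty\}$.

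Our first theorem shows that explosion occurs.

\begin{theorem}\label{th:1}
There are constants $c,C>0$, depending only on $\gamma$ and the initial data, with the following property. Suppose that $0<t\le1$, $0<\lambda t^2\le1$, and $N\ge C/t$, and set $p:=\exp\{-C/(\lambda^2t^4)\}$. Then
\begin{equation}\label{main1}
\P\{T_N\le t\}\ge p,\qquad
\P\{T_N>t\}\le\frac2p\exp\Big(-\frac{cp}{t^3}\Big).
\end{equation}
The same bounds hold for $T_\infty$.
\end{theorem}

In particular, $\P\{T_\infty\le t\}>0$ for all $t,\lambda>0$ and all initial data. The choice $t=\lambda^{-1/2}$ shows that the probability of global existence is at most $C\exp\{-c\lambda^{3/2}\}$. Our second theorem shows that the orders in Theorem \ref{th:1} are correct.

\begin{theorem}\label{th:2}
Suppose that $u_0=u_1=0$. There are constants $c,C>0$, depending only on $\gamma$, such that for all $0<t\le1$, $\lambda>0$, and $N\ge1$,
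\begin{equation}\label{main2}
\P\{T_N\le t\}\le\frac{C}{t^3}\exp\Big(-\frac{c}{\lambda^2t^4}\Big).
\end{equation}
Moreover, there are constants $0<a<b<\infty$ such that
\begin{equation}\label{main3}
\lim_{\lambda\to\infty}\liminf_{N\to\infty}
\P\big\{a\le(\lambda^2\log\lambda)^{1/4}\,T_N\le b\big\}=1 .
\end{equation}
\end{theorem}

In Section \ref{sec:damped} we prove that if $\gamma>0$, then $T_\infty<\infty$ almost surely at every noise level, with an exponential tail. That result covers the hyperbolic $\Phi^3_3$ model of \cite{OOT} when its taming term is removed. We do not know whether the probability of explosion is exactly one when $\gamma=0$ and $\lambda$ is fixed.

The main step is to replace the constant test function behind \eqref{jensen} by a random one. It is positive, and it solves the adjoint wave equation with potential $2Z_N$, up to an error that stays bounded in $L^2$. We then complete a square, as in the deterministic test function method; see Baras and Pierre \cite{BP}. Our test function is a variant of the chaos series for the hyperbolic Anderson model; see Balan \cite{Balan} and Balan, Chen, and Chen \cite{BCC}. The use of multilinear dispersion and of the symmetry $n\mapsto-n$ to control resonant terms comes from \cite{GKO2}. The random operators of Section \ref{sec:3} are related to those of \cite{GKO2} and of Deng, Nahmod, and Yue \cite{DNY}. The idea of combining pathwise bounds with Borell's inequality is familiar from rough paths; see Friz and Oberhauser \cite{FO}. We do not use the local theory of \cite{GKO2}.

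\section{Proof of Theorem \ref{th:1}}

We first rescale the equation and put it in mild form. For $\ell\ge1$, the function $u(t,x):=\ell^{-2}u_N(t/\ell,x/\ell)$ lives on $\T_\ell:=(\R/2\pi\ell\Z)^3$. It solves an equation of the form \eqref{SWE}, with operator and noise level
\[
\cL:=\partial_t^2+2\gamma\ell^{-1}\partial_t+\ell^{-2}-\Delta,\qquad \eps:=\lambda\ell^{-2}.
\]
We keep the names $\xi$ and $\pi_N$ for the rescaled white noise and for the projection onto $|n|\le N/\ell$. On $\T_\ell$, $\d x$ denotes $(2\pi)^{-3}$ times Lebesgue measure and $d(x,y)$ denotes distance. We write $\int\d n$ for $\ell^{-3}\sum_{n\in\ell^{-1}\Z^3}$, so that Plancherel's identity holds with constant one. Also, $\jb{n}:=(1+|n|^2)^{1/2}$.

The propagator $G(\tau)$ of $\cL$ has the symbol
\[
G_n(\tau):=\e^{-\gamma\tau/\ell}\,\frac{\sin(\omega_n\tau)}{\omega_n}\ind_{\{\tau>0\}},
\qquad \omega_n:=\big(|n|^2+(1-\gamma^2)\ell^{-2}\big)^{1/2},
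\]
and it propagates with speed one. We work on a time interval $[0,T]$ and set
\[
(\G f)(t):=\int_0^tG(t-r)f(r)\,\d r,\qquad
(\G^*f)(t):=\int_t^TG(r-t)f(r)\,\d r .
\]
Thus $\G^*$ inverts the adjoint $\cL^*$ with zero data at time $T$. The mild form is
\begin{equation}\label{mild}
u=U+Z+\G(u^2-\sigma),\qquad Z(t):=\eps\int_{t_0}^tG(t-r)\,\pi_N\xi(\d r),
\end{equation}
where $U$ is the free evolution of the rescaled data, $\sigma:=\E Z^2$, and $t_0=0$. We write $\wick:=Z^2-\sigma$.

Section \ref{sec:damped} needs the same estimates on long time intervals, and also with $t_0=-\infty$. We therefore treat two regimes together:
\begin{itemize}
\item[(S)] $T=1$, $\ell\ge1$, $0<\eps\le1$, and $t_0=0$. Here we set $\kappa:=1$.
\item[(L)] $T\ge1$, $\ell=1$, $\gamma>0$, and $t_0\in\{0,-\infty\}$. Here we set $\kappa:=\gamma$.
\end{itemize}
Constants may depend on $\gamma$ and the data, and in (L) on $\eps=\lambda$. They never depend on $N$, $\ell$, or $T$. In both regimes, $\sup_t\|U(t)\|_{L^2}\le C$, and
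\begin{equation}\label{Gbound}
\jb{n}|G_n(\tau)|+|G_n'(\tau)|\le C\e^{-\kappa\tau}\qquad(0<\tau<T-t_0).
\end{equation}

Let $H:=L^2((t_0,\infty)\times\T_\ell)$ and $\mathfrak h:=L^2(t_0,\infty)$. We identify $f\in H$ with the $\mathfrak h$-valued function $n\mapsto\int f(\cdot,y)\e^{\im n\cdot y}\,\d y$. An element of $H^{\otimes k}$ is then an $\mathfrak h^{\otimes k}$-valued function of $(n_1,\dots,n_k)$. Let $I_k$ denote the $k$-fold Wiener integral. For $z=(t,x)$ we have $Z(z)=I_1(\zeta(z))$, where
\begin{equation}\label{zeta}
\zeta(z)(n)=\e^{\im n\cdot x}\zeta_n(t),\qquad
\zeta_n(t):=\eps\ind_{\{|n|\le N/\ell\}}G_n(t-\cdot),\qquad
\|\zeta_n(t)\|_{\mathfrak h}\le\frac{C\eps}{\jb n}.
\end{equation}
Given a tensor $f(z)\in H^{\otimes k}$, not necessarily symmetric, let $f^{[i]}(z)$ be its contraction with $\zeta(z)$ in the $i$th slot. Let $f^{[i,i']}(z)$ be its contraction with $\zeta(z)$ in each of the slots $i$ and $i'$. The product formula and hypercontractivity \cite[Chapter 1]{Nualart} give
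\begin{gather}
Z\,I_k(f)=I_{k+1}(f\otimes\zeta)+\sum_iI_{k-1}(f^{[i]}),\label{prod1}\\
\wick\,I_k(f)=I_{k+2}(f\otimes\zeta\otimes\zeta)+2\sum_iI_k(f^{[i]}\otimes\zeta)
+2\sum_{i<i'}I_{k-2}(f^{[i,i']}),\label{prod2}\\
\|I_k(f)\|_{L^q(\P)}\le(q-1)^{k/2}\sqrt{k!}\,\|f\|\qquad(q\ge2).\label{hyper}
\end{gather}
The last bound holds for Hilbert-valued integrals too.

We regard $Z$ and $u$ as functions of the noise path, and we use two facts about shifts of that path by $h\in H$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{CM}
\P(B+h)\ge\P(B)^2\e^{-\|h\|^2}.
\end{equation}
Next, suppose that $A$ and $B$ are events, and that $\|h\|\ge D$ whenever $\xi\in B$ and $\xi+h\in A$. Borell's inequality \cite{Borell} states that $\Phi^{-1}(\P(A))+\Phi^{-1}(\P(B))\le-D$, where $\Phi$ is the normal distribution function. Since $\Phi(-y)\le\e^{-y^2/2}$ for $y\ge0$,
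\begin{equation}\label{Borell}
\P(A)\P(B)\le\e^{-D^2/4}.
\end{equation}

We also use two elementary bounds, which are uniform in $\ell\ge1$. The first is
\begin{equation}\label{conv}
\int\frac{\d n}{\jb n^{a}\jb{m+n}^{b}}\le C\jb m^{3-a-b}\qquad(a,b<3<a+b).
\end{equation}
For the second, let $A_{ij}(m):=\{n:\,i\le|n|<i+1,\ j\le|m+n|<j+1\}$ for integers $i,j\ge0$. This set is empty unless $|i-j|\le|m|+1$, and
\begin{equation}\label{count}
\int_{A_{ij}(m)}\d n\le C\,\frac{\jb i\jb j}{\jb m}.
\end{equation}
This is clear when $|m|\le1$. Otherwise, attach a cube of side $1/\ell$ to each lattice point. Then use the coordinates $r_1=|n|$ and $r_2=|m+n|$, in which the volume element of $\R^3$ is $2\pi|m|^{-1}r_1r_2\,\d r_1\,\d r_2$.

Our first lemma controls the one contraction that does not converge absolutely. Its second bound is for use in Section \ref{sec:3}.

\begin{lemma}\label{lem:loop}
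Let $B=-B$ be a set of frequencies, and define
\[
\Pi_m(t,t'):=\int_BG_{m+n}(|t-t'|)\,\big(\zeta_n(t),\zeta_n(t')\big)_{\mathfrak h}\,\d n .
\]
Then, uniformly in $B$ and $t\in[0,T]$,
\begin{equation}\label{loop1}
\int_0^T\e^{\kappa|t-t'|}|\Pi_m(t,t')|\,\d t'\le C\eps^2\jb m^{-1/4}.
\end{equation}
In regime \textup{(S)}, for $0\le r\le t\le1$,
\begin{equation}\label{loop2}
\Big|\int_r^t\Pi_m(t,t')G_m(t'-r)\,\d t'\Big|\le C\eps^2\jb m^{-7/4}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $B\subset\{|n|\le N/\ell\}$. Set $\tau:=|t-t'|$, $D:=(t\wedge t')-t_0$, and $\theta:=\frac12\int_0^D\e^{-2\gamma r/\ell}\,\d r\le C$. Then
\begin{align*}
\big(\zeta_n(t),\zeta_n(t')\big)_{\mathfrak h}
&=\frac{\eps^2\e^{-\gamma\tau/\ell}}{2\omega_n^2}\int_0^D\e^{-2\gamma r/\ell}
\big[\cos(\omega_n\tau)-\cos(\omega_n(\tau+2r))\big]\d r\\
&=\eps^2\e^{-\gamma\tau/\ell}\big[\theta\jb n^{-2}\cos(\omega_n\tau)+O(\jb n^{-3})\big].
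\end{align*}
For $|n|\ge1$ this follows from integration by parts, and for $|n|<1$ it follows from \eqref{Gbound}. Likewise, $G_n(\tau)=\e^{-\gamma\tau/\ell}[\jb n^{-1}\sin(\omega_n\tau)+O(\jb n^{-2})]$. By \eqref{conv},
\[
\Pi_m(t,t')=\eps^2\e^{-2\gamma\tau/\ell}\bigg[\frac\theta2\sum_\pm\int_B
\frac{\sin((\omega_{m+n}\pm\omega_n)\tau)}{\jb{m+n}\jb n^2}\,\d n+O(\jb m^{-3/4})\bigg].
\]

Consider the minus sign, in the range $|n|>4\jb m^3$. There,
\[
\omega_{m\pm n}-\omega_n=\pm\frac{m\cdot n}{\omega_n}+O\Big(\frac{|m|^2}{|n|}\Big),\qquad
\frac1{\jb{m\pm n}}=\frac1{\jb n}+O\Big(\frac{|m|}{|n|^2}\Big).
\]
Hence the integrands at $n$ and $-n$ add up to $O((1+\tau)\jb m^2|n|^{-4})$, and this range contributes $O((1+\tau)/\jb m)$. It follows that
\begin{equation}\label{Pinu}
\Pi_m(t,t')=\eps^2\e^{-2\gamma\tau/\ell}\Big[\frac\theta2\int_\R\sin(y\tau)\,\nu(\d y)
+O\big((1+\tau)\jb m^{-3/4}\big)\Big].
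\end{equation}
Here $\nu$ is the sum of two images of the measure $\ind_B(n)\jb{m+n}^{-1}\jb n^{-2}\d n$. The first is taken under $n\mapsto\omega_{m+n}+\omega_n$. The second is taken under $n\mapsto\omega_{m+n}-\omega_n$, after restriction to $|n|\le4\jb m^3$. We claim that
\begin{equation}\label{nuk}
\nu_k:=\nu([k,k+1))\le\frac{C\log(2+|m|)}{\jb m+|k|}\qquad(k\in\Z).
\end{equation}
Indeed, by \eqref{count}, each $A_{ij}(m)$ has mass at most $C/(\jb m\jb i)$. Given $k$ and $i$, only boundedly many $j$ contribute to $\nu_k$. For the first image we must have $|2i-k|\le|m|+5$. For the second we must have $i\le4\jb m^3$ and $|k|\le|m|+1$. Summation over $i$ gives \eqref{nuk} in both cases.

Let $I$ be an interval of length one. Majorize $\ind_I$ by a translate of a fixed Schwartz function to find that
\[
\int_I\Big|\int\e^{\im y\tau}\nu(\d y)\Big|^2\d\tau
\le C\iint\frac{\nu(\d y)\,\nu(\d y')}{\jb{y-y'}^2}\le C\sum_k\nu_k^2\le C\jb m^{-1/2}.
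\]
We insert this into \eqref{Pinu} and sum over unit intervals to obtain \eqref{loop1}.

For $|m|<1$, \eqref{loop2} follows from \eqref{loop1}. For $|m|\ge1$, we insert \eqref{Pinu} and integrate by parts in $t'$, noting that $\theta$ and the exponential factors have bounded derivatives. The left side of \eqref{loop2} is then at most
\[
\frac{C\eps^2}{\jb m}\bigg[\sum_k\frac{\nu_k}{\jb{|k|-|m|}}+\jb m^{-3/4}\bigg]\le C\eps^2\jb m^{-7/4}.\qedhere
\]
\end{proof}

The next lemma handles the remaining sums over frequencies.

\begin{lemma}\label{lem:chain}
Let $k\ge0$, $M_1,\dots,M_k\ge1$, and $J\subset\{1,\dots,k\}$. Fix a frequency $m_0$ and set $m_i:=m_0+n_1+\dots+n_i$. Suppose either that $a\le-1/4$, or that $a\le1/8$, $k\ge1$, and $k\notin J$. Integrate the function
\[
\jb{m_k}^a\prod_{i=1}^k\frac{\ind\{\jb{n_i}\ge M_i\}}{\jb{n_i}\jb{m_i}}
\]
over $(n_i)_{i\in J}$. The $L^2$ norm of the result, in the other variables, is at most $C^k\prod_{i\notin J}M_i^{-1/8}$.
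\end{lemma}

\begin{proof}
By Minkowski's inequality, it suffices to bound the iterated norm in which $n_k$ is innermost and $n_1$ is outermost, with $L^1$ for $i\in J$ and $L^2$ for $i\notin J$. By \eqref{conv},
\[
\int_{\jb n\ge M}\frac{\jb{m+n}^{1/4}\,\d n}{\jb n^2\jb{m+n}^2}\le\frac{C}{M^{1/4}\jb m^{1/2}},
\qquad
\int\frac{\jb{m+n}^{-1/4}\,\d n}{\jb n^2\jb{m+n}}\le\frac{C}{\jb m^{1/4}}.
\]
To apply the second bound, we make the following convention, which is part of the statement: \emph{each variable $n_i$ with $i\in J$ is integrated against $\jb{n_i}^{-1}\d n_i$}. By \eqref{zeta}, this is the weight that a contraction supplies.

Thus an $L^2$ step turns a factor $\jb{m_i}^{a}$ with $a\le1/8$ into $CM_i^{-1/8}\jb{m_{i-1}}^{-1/4}$. An $L^1$ step turns $\jb{m_i}^{-1/4}$ into $C\jb{m_{i-1}}^{-1/4}$. We iterate from $i=k$ down to $i=1$.
\end{proof}

We can now state the substitute for \eqref{jensen}. Fix $x_0\in\T_\ell$, and define
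\begin{equation}\label{chi}
s:=T-t,\qquad\alpha(s):=\frac{s^4}{1+s^4},\qquad
\chi(t,x):=\alpha(s)\exp\Big(-\frac\kappa4\big[s\vee d(x,x_0)\big]\Big).
\end{equation}
Double integrals are over $[0,T]\times\T_\ell$. Note that $\chi\le1$ and $\iint\chi\le C$.

\begin{proposition}[A Kaplan inequality]\label{pr:kaplan}
There are a constant $K$, an event $\Omega_0$ with $\P(\Omega_0)\ge1/2$, and a random function $\phi$ such that the following holds on $\Omega_0$. First, $K^{-1}\chi\le\phi\le K\chi$. Second, if $u,F\in L^2([0,T]\times\T_\ell)$ and $V\in L^\infty([0,T];H^1)$ satisfy
\begin{equation}\label{forced}
u=U+V+Z+\G(u^2-\sigma+F),
\end{equation}
then
\begin{equation}\label{kaplan}
\iint\phi F\le K+K\sup_{t\le T}\e^{-\kappa(T-t)/10}\|V(t)\|_{H^1}.
\end{equation}
\end{proposition}

\begin{proof}
We use $s=T-t$ as the time variable, so that $\G^*$ integrates from $0$ to $s$.

\emph{Step 1: A non-random approximation.}
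Let $\eta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$, and equal to $0$ on $[2,\infty)$. For $j\ge0$, let $\beta_j(s):=\alpha(s)\eta(s-j)$. Let $\vartheta_j$ be the convolution of $\ind\{d(\cdot,x_0)\le j+8\}$ with a fixed smooth probability density supported in the unit ball. In regime (L), $\vartheta_j\equiv1$. Define
\[
\phi^0:=\sum_{j\ge0}\e^{-\kappa j/4}\beta_j\vartheta_j .
\]
With $r:=s\vee d(x,x_0)$, the product $\beta_j\vartheta_j$ equals $\alpha(s)$ when $j\ge r$, and it vanishes when $j<r-9$. Also $|\alpha'|+|\alpha''|\le C\sqrt\alpha$. Therefore $|\cL^*\phi^0|\le C\sqrt\alpha\,\e^{-\kappa r/4}$, and
\begin{equation}\label{phi0}
c\chi\le\phi^0\le C\chi,\qquad\iint\frac{|\cL^*\phi^0|^2}{\chi}\le C .
\end{equation}
We measure the correction to the $j$th term by means of
\[
w_j(s):=\alpha(s)\e^{-\kappa(s-j)_+/2},\qquad W_j(s,x):=w_j(s)\ind\{d(x,x_0)\le j+10\}.
\]
These weights satisfy $\beta_j\le Cw_j$, and
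\begin{equation}\label{W}
\e^{-\kappa j/4}W_j\le C\chi,\qquad\iint W_j\le C\jb j^3,\qquad
w_j(s')\le\e^{\kappa(s-s')/2}w_j(s)\quad(s'\le s).
\end{equation}

\emph{Step 2: The correction.}
Let $M\ge1$ be a constant to be chosen, and set $M_{j,k}:=2^k(1+j)^{64}M$. Write $\zeta^{\ge L}$ and $\zeta^{<L}$ for the parts of $\zeta$ with $\jb n\ge L$ and $\jb n<L$. Define
\begin{gather*}
f_{j,0}:=\beta_j\vartheta_j,\qquad f_{j,k}:=2\G^*\big(f_{j,k-1}\otimes\zeta^{\ge M_{j,k}}\big),\\
\psi_j:=\sum_{k\ge1}I_k(f_{j,k}),\qquad\phi:=\phi^0+\sum_{j\ge0}\e^{-\kappa j/4}\psi_j .
\end{gather*}
For fixed $N$, only finitely many $f_{j,k}$ with $k\ge1$ are non-zero. Each $I_k(f_{j,k})$ is a time integral of Wick polynomials in finitely many continuous Gaussian processes. So, almost surely, $\phi$ is $C^2$ in time and smooth in space, and $\phi=\G^*\cL^*\phi$.

Let $c_k$ denote any sequence of the form $C^k2^{-k^2/16}$. We claim that for $k\ge1$,
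\begin{gather}
\|f_{j,k}(z)\|\le c_kM^{-1/8}\jb j^{-6}(s\wedge1)W_j(z),\label{f1}\\
\|f_{j,k}^{[i]}(z)\|+\|f_{j,k}^{[i,i']}(z)\|\le c_k\jb j^2W_j(z).\label{f2}
\end{gather}
The left sides vanish when $d(x,x_0)>j+10$. This follows from finite speed of propagation in (S), and it is vacuous in (L). Since $\int|\widehat\vartheta_j(m_0)|\,\d m_0\le C\|\vartheta_j\|_{H^2}\le C\jb j^2$, we may replace $\vartheta_j$ by $\e^{\im m_0\cdot x}$ at the cost of a factor $C\jb j^2$. The value of $f_{j,k}(s,x)$ at $(n_1,\dots,n_k)$ is then
\begin{equation}\label{explicit}
2^k\e^{\im m_k\cdot x}\int_{0<s_1<\dots<s_k<s}\beta_j(s_1)
\prod_{i=1}^kG_{m_i}(s_{i+1}-s_i)\bigotimes_{i=1}^k\zeta^{\ge M_{j,i}}_{n_i}(T-s_i)\,\d s_1\cdots\d s_k ,
\end{equation}
where $s_{k+1}:=s$. By \eqref{W}, $\int_0^s\e^{-\kappa(s-s')}w_j(s')\,\d s'\le C(s\wedge1)w_j(s)$. Hence \eqref{Gbound} and \eqref{zeta} bound the norm of \eqref{explicit} by
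\[
C^k(s\wedge1)w_j(s)\prod_{i=1}^k\frac{\ind\{\jb{n_i}\ge M_{j,i}\}}{\jb{n_i}\jb{m_i}}.
\]
A contraction in slot $i$ integrates this bound against $C\jb{n_i}^{-1}\d n_i$. Lemma \ref{lem:chain}, with $J$ the set of contracted slots, now gives \eqref{f1}. It also gives \eqref{f2} when slot $k$ is not contracted.

The contraction of \eqref{explicit} in slot $k$ equals
\[
2\int_0^s\Pi_{m_{k-1}}(T-s,T-s')\,f_{j,k-1}(s',x)(n_1,\dots,n_{k-1})\,\d s',
\]
with $B=\{\jb n\ge M_{j,k}\}$. By \eqref{loop1} and \eqref{W}, its norm is at most
\[
C^kw_j(s)\jb{m_{k-1}}^{-1/4}\prod_{i=1}^{k-1}\frac{\ind\{\jb{n_i}\ge M_{j,i}\}}{\jb{n_i}\jb{m_i}}.
\]
Lemma \ref{lem:chain}, with $a=-1/4$, gives the remaining cases of \eqref{f2}.

\emph{Step 3: Positivity.}
Cover $(0,T]$ by the intervals $[2^{-i-1},2^{-i}]$, $i\ge0$, and $[i,i+1]\cap[0,T]$, $i\ge1$. Cover $\{d(\cdot,x_0)\le j+10\}$ by at most $C\jb j^3$ unit balls. Let $I\times D$ be one of the resulting boxes, and let $s_I:=\max I$.

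By \eqref{Gbound}, the factor $\e^{\im m_k\cdot x}G_{m_k}(s-s_k)$ in \eqref{explicit} changes by at most
\[
C\e^{-\kappa(s_I-s_k)}\jb{m_k}^{-7/8}|z-z'|^{1/8}
\]
between two points $z,z'$ of the box. Lemma \ref{lem:chain}, with $a=1/8$, therefore yields
\[
\|f_{j,k}(z)-f_{j,k}(z')\|\le c_kM^{-1/8}\jb j^{-6}(s_I\wedge1)w_j(s_I)|z-z'|^{1/8}.
\]
We apply \eqref{hyper} with $q=40$ and sum over $k$. Kolmogorov's continuity theorem, applied after stretching $I$ to unit length, and \eqref{f1} give
\[
\E\sup_{I\times D}|\psi_j|\le CM^{-1/8}\jb j^{-6}(s_I\wedge1)w_j(s_I).
\]
On the box, $\chi\ge c\,\alpha(s_I)\e^{-\kappa(s_I\vee j)/4}$. Consequently,
\[
\E\sup\frac{|\phi-\phi^0|}{\chi}\le CM^{-1/8}\sum_j\jb j^{-3}\sum_I(s_I\wedge1)\e^{-\kappa(s_I-j)_+/4}\le CM^{-1/8},
\]
because the inner sum is $O(\jb j)$. By \eqref{phi0}, we can fix $M$ so large that $\frac12\phi^0\le\phi\le\frac32\phi^0$ with probability at least $3/4$.

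\emph{Step 4: The singular terms.}
Let $g:=\cL^*\phi-2Z\phi$. By \eqref{prod1}, $g=\cL^*\phi^0-2\sum_j\e^{-\kappa j/4}g_j$, where
\[
g_j:=\sum_{k\ge0}\Big[I_{k+1}\big(f_{j,k}\otimes\zeta^{<M_{j,k+1}}\big)+\sum_{i=1}^kI_{k-1}\big(f_{j,k}^{[i]}\big)\Big].
\]
Since $\|\zeta^{<L}\|\le C\sqrt L$, \eqref{f1} and \eqref{f2} give $\|g_j(z)\|_{L^2(\P)}\le C\jb j^{34}W_j(z)$. By \eqref{phi0} and \eqref{W},
\begin{equation}\label{g}
\Big(\E\iint\frac{g^2}{\chi}\Big)^{1/2}\le C+C\sum_j\jb j^{36}\e^{-\kappa j/8}\le C .
\end{equation}

At a fixed time, every Hilbert-valued function $f$ on $\T_\ell$ satisfies
\[
\Big\|\int f\otimes\zeta\,\d x\Big\|\le C\|f\|_{H^{-1}},\qquad
\|f\otimes\zeta\|_{H^{-1}}\le C\|f\|_{L^2}.
\]
Both bounds follow from Plancherel's identity and \eqref{zeta}; the second also uses \eqref{conv}. Together they give $\|\int f\otimes\zeta\otimes\zeta\,\d x\|\le C\|f\|_{L^2}$. Let $\phi_j:=\sum_{k\ge0}I_k(f_{j,k})$. We expand by \eqref{prod1} and \eqref{prod2}, and apply these bounds with \eqref{f1} and \eqref{f2}. We find that each of
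\[
\int\phi_j\wick\,\d x,\qquad\int\phi_jZU\,\d x,\qquad\|\phi_jZ\|_{H^{-1}}
\]
has $L^2(\P)$ norm at most $C\jb j^5w_j(s)$. Since $\int\e^{\kappa s/10}w_j(s)\,\d s\le C\e^{\kappa j/10}$, summation over $j$ gives
\begin{equation}\label{rest}
\E\bigg[\Big|\iint\phi\wick\Big|+\Big|\iint\phi ZU\Big|+\int_0^T\e^{\kappa s/10}\|\phi Z\|_{H^{-1}}\,\d s\bigg]\le C .
\end{equation}
By Markov's inequality, there is an event $\Omega_0$ of probability at least $1/2$ on which $\frac12\phi^0\le\phi\le\frac32\phi^0$ and the random variables in \eqref{g} and \eqref{rest} are at most a constant.

\emph{Step 5: Completing the square.}
Suppose that \eqref{forced} holds, and set $v:=u-Z$. Then $v-U-V=\G(v^2+2Zv+\wick+F)$. We integrate this against $\cL^*\phi=g+2Z\phi$. The term $2\iint\phi Zv$ appears on both sides and cancels, which leaves
\[
\iint\phi F=\iint(gv-\phi v^2)-\iint(g+2Z\phi)(U+V)-\iint\phi\wick .
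\]
On $\Omega_0$ we have $gv-\phi v^2\le g^2/(4\phi)\le Cg^2/\chi$. Moreover, since $\chi\le\e^{-\kappa s/4}$,
\[
\|\sqrt\chi\,(U+V)\|_{L^2}\le C+C\sup\e^{-\kappa s/10}\|V\|_{H^1}.
\]
The Cauchy--Schwarz inequality and the definition of $\Omega_0$ now give \eqref{kaplan}.
\end{proof}

\begin{proof}[Proof of the first bound in Theorem \ref{th:1}]
Take $\ell:=1/t$. We are in regime (S), with $\eps=\lambda t^2$. On the event $A:=\{T_N>t\}$, equation \eqref{mild} has a square-integrable solution on $[0,1]\times\T_\ell$.

Fix $x_0$, and let $\vartheta_0$ be as in the preceding proof. Since $\|\vartheta_0-\pi_N\vartheta_0\|_{L^2}\le C\ell/N$, we have on $\Omega_0$,
\[
\iint\phi\,\pi_N\vartheta_0\ge K^{-1}\iint\chi\vartheta_0-\frac{CK\ell}{N}\ge c ,
\]
provided that $N/\ell$ exceeds a large constant. Choose a constant $R$ such that $Rc\ge K+1$, and set
\[
h_0:=R\eps^{-1}\ind_{[0,1]}\otimes\vartheta_0,\qquad B:=\Omega_0+h_0 .
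\]
Because $\eps\le1$, \eqref{CM} gives $\P(B)\ge\exp\{-C/\eps^2\}=p$.

Suppose that $\xi\in B$, $h\in H$, and $\xi+h\in A$. We apply Proposition \ref{pr:kaplan} at the noise path $\xi-h_0\in\Omega_0$. The solution driven by $\xi+h$ satisfies \eqref{forced} with $V=0$ and $F=R\pi_N\vartheta_0+\eps\pi_Nh$. Hence $K+1+\eps\iint\phi\,\pi_Nh\le K$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cost}
\iint\chi\,|\pi_Nh|^2\ge c .
\end{equation}
In particular $h\ne0$. So $A$ and $B$ are disjoint, and $\P\{T_N\le t\}\ge p$.
\end{proof}

\begin{proof}[Proof of the second bound in Theorem \ref{th:1}]
Choose $L:=\lfloor\ell\rfloor^3$ points of $\T_\ell$ at mutual distance at least $2\pi$. Using each of them as $x_0$, we obtain weights $\chi_1,\dots,\chi_L$ and events $B_1,\dots,B_L$. These satisfy $\sum_i\chi_i\le C$ and $\P(B_i)\ge p$.

Let $B_*$ be the event that at least $pL/2$ of the $B_i$ occur. The number that occur is at most $L$ and has mean at least $pL$. Therefore $\P(B_*)\ge p/2$; no independence is needed. If $\xi\in B_*$ and $\xi+h\in A$, then we may sum \eqref{cost} over those $i$ with $\xi\in B_i$. This gives $\|h\|^2\ge cpL$. Since $L\ge t^{-3}/8$, the second bound follows from \eqref{Borell}.

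Finally, $\P\{T_\infty>t\}\le\liminf_N\P\{T_N>t\}$ by Fatou's lemma. So both bounds pass to $T_\infty$.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{sec:3}

We stay in regime (S), now with $U=0$. The function $v:=u-Z$ has the mild form
\[
v=\G(v^2+2Zv+\wick).
\]
We shall remove the last two terms by means of a series that runs forward in time. Since the time interval is bounded, no frequency thresholds are needed.

Define tensors with slots $0,1,\dots,k$, one frequency at a time, by
\[
\Theta_0(t,x)(n_0):=\e^{\im n_0\cdot x}G_{n_0}(t-\cdot),\qquad
\Theta_k:=2\G(\Theta_{k-1}\otimes\zeta).
\]
The tensor $\Theta_0(z)$ is the kernel of $\G$, and it does not belong to $H$. The later ones are better.

\begin{lemma}\label{lem:forward}
For all $k\ge1$ and $z\in[0,1]\times\T_\ell$,
\[
\|\Theta_k(z)\|+\sum_{i=1}^k\|\Theta_k^{[i]}(z)\|\le\frac{(C\eps)^k}{k!}.
\]
\end{lemma}

\begin{proof}
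Let $\rho(m,n)$ be the maximum of $\jb{|m+n|\pm|m|\pm|n|}^{-1}$ over the four choices of signs. For $r,r',t\in[0,1]$,
\begin{equation}\label{vertex}
\Big|\int_0^tG_{m+n}(t-t_1)G_m(t_1-r)G_n(t_1-r')\,\d t_1\Big|\le\frac{C\rho(m,n)}{\jb m\jb n\jb{m+n}}.
\end{equation}
Indeed, if one of $|m|,|n|,|m+n|$ is less than one, then $\rho\ge1/3$ and \eqref{Gbound} suffices. Otherwise, we expand the three sines into exponentials and integrate over $[r\vee r',t]$. Next, \eqref{count} and the one-dimensional form of \eqref{conv} give
\begin{equation}\label{rho}\begin{split}
\int\frac{\rho(m,n)\,\d n}{\jb n^2\jb{m+n}^{3/2}}
&\le\frac C{\jb m}\sum_{\pm,\pm}\sum_{i,j\ge0}\frac1{\jb i\jb j^{1/2}\jb{j\pm i\pm|m|}}\\
&\le\frac C{\jb m}\sum_\pm\sum_{j\ge0}\frac1{\jb j^{1/2}\jb{j\pm|m|}^{3/4}}\le C\jb m^{-5/4}.
\end{split}\end{equation}

Write $m_i:=n_0+\dots+n_i$. The tensor $\Theta_k$ is an integral over $k$ ordered times. We apply \eqref{vertex} to the earliest of them. The others range over a simplex of volume at most $1/(k-1)!$. Hence
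\begin{equation}\label{Theta}
\|\Theta_k(z)(n_0,\dots,n_k)\|\le\frac{(C\eps)^k}{k!}\,\frac{\rho(n_0,n_1)}{\jb{n_0}}\prod_{i=1}^k\frac1{\jb{n_i}\jb{m_i}}.
\end{equation}
Lemma \ref{lem:chain}, with all $M_i=1$, disposes of $n_2,\dots,n_k$ uniformly in $m_1$. By \eqref{rho}, the remaining factor satisfies
\[
\iint\frac{\rho(n_0,n_1)^2}{\jb{n_0}^2\jb{n_1}^2\jb{m_1}^2}\,\d n_1\,\d n_0\le C\int\jb{n_0}^{-13/4}\,\d n_0\le C .
\]
This bounds $\Theta_k$, and it bounds $\Theta_k^{[i]}$ for $2\le i<k$.

If $i=1<k$, then we take the $L^2$ norm of \eqref{Theta} in $n_2,\dots,n_k$ first, by Minkowski's inequality. By \eqref{conv}, this produces a factor $C^k\jb{m_1}^{-1/2}$. The contraction in $n_1$ is then bounded by \eqref{rho}. What remains is $\jb{n_0}^{-9/4}$, which is square integrable.

Finally, at the frequencies $(n_0,\dots,n_{k-1})$,
\[
\Theta_k^{[k]}(t,x)=2\int_0^t\Pi_{m_{k-1}}(t,t')\,\Theta_{k-1}(t',x)\,\d t'.
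\]
For $k\ge2$ we use \eqref{loop1} and \eqref{Theta}. For $k=1$ we use \eqref{loop2}, since $\jb{n_0}^{-7/4}$ is square integrable.
\end{proof}

For $x_0\in\T_\ell$, consider the cone $Q:=\{(t,x):\,0\le t\le1,\ d(x,x_0)\le2-t\}$. Below, $L^2$ means $L^2([0,1]\times\T_\ell)$.

\begin{proposition}[A parametrix]\label{pr:param}
There are random functions $Y,e$ and random linear operators $\mathcal R,\mathcal E$ with the following property. Almost surely, for every $f\in L^2$, the function $v:=Y+\G f+\mathcal Rf$ satisfies
\begin{equation}\label{param}
v=\G\big(2Zv+\wick+f-e-\mathcal Ef\big).
\end{equation}
Moreover, for every cone $Q$,
\begin{equation}\label{small}
\E\Big[\|Y\|_{L^4(Q)}+\|e\|_{L^2(Q)}+\|\mathcal R\|_{L^2\to L^4(Q)}+\|\mathcal E\|_{L^2\to L^2(Q)}\Big]\le C\eps .
\end{equation}
\end{proposition}

\begin{proof}
If we integrate in every slot except slot $0$, then $I_k(\Theta_k(z))$ and $I_{k-1}(\Theta_k^{[i]}(z))$ are random elements of $H$. Set
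\[
\mathcal Rf:=\sum_{k\ge1}\big(I_k(\Theta_k),f\big)_H,\qquad
\mathcal Ef:=2\sum_{k\ge1}\sum_{i=1}^k\big(I_{k-1}(\Theta_k^{[i]}),f\big)_H .
\]
Let $\bar\Theta_k:=\eps\ind\{|n_0|\le N/\ell\}\Theta_k$. This tensor is symmetric in slots $0$ and $1$, so $\bar\Theta_k^{[0]}=\bar\Theta_k^{[1]}$. Integrating now in all slots, set
\[
Y:=\frac12\sum_{k\ge1}I_{k+1}(\bar\Theta_k),\qquad
e:=\sum_{k\ge1}\sum_{i=0}^kI_k(\bar\Theta_k^{[i]}).
\]
The norm of an operator from $L^2$ to $L^q(Q)$ is at most the $L^q(Q;H)$ norm of its kernel. Hence Lemma \ref{lem:forward} and \eqref{hyper} give \eqref{small}. They also show that all four series converge absolutely, almost surely, in the corresponding norms on the whole torus.

By \eqref{prod1} and the recursion for $\Theta_k$,
\[
\mathcal Rf=\G\big(2Z(\G f+\mathcal Rf)-\mathcal Ef\big),\qquad Y=\G\big(\wick+2ZY-e\big).
\]
We may sum term by term because $Z$ is a bounded function for fixed $N$. The first identity holds almost surely for each $f$ with finitely many Fourier modes. By continuity and separability, it holds for all $f$ at once. The sum of the two identities is \eqref{param}.
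\end{proof}

\begin{proof}[Proof of \eqref{main2}]
Take $\ell:=1/t$, so that $\eps=\lambda t^2$. By enlarging $C$, we may assume that $\eps$ is smaller than any given constant. Let $T':=\ell T_N$ be the rescaled lifespan. If $T'\le1$, then $u\notin L^4([0,T')\times\T_\ell)$. Otherwise, the energy estimate would bound $u-Z$ in the energy space, and the solution would extend past $T'$. Thus $\{T_N\le t\}$ is covered by at most $C\ell^3$ events of the form
\[
A_Q:=\big\{u\notin L^4\big(Q\cap([0,T')\times\T_\ell)\big)\big\}.
\]

Fix $Q$. Let $\Omega_Q$ be an event of probability at least $1/2$ on which \eqref{param} holds and the four norms in \eqref{small} are at most $C\eps$. The energy estimate and the Sobolev inequality show that $\G:L^2\to L^4$ is bounded, uniformly in $\ell$. For $\xi\in\Omega_Q$ and $h\in H$, consider the map
\[
f\mapsto\ind_Q\big[(Y+\G f+\mathcal Rf)^2+e+\mathcal Ef+\eps\pi_Nh\big].
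\]
On the ball $\{\|f\|_{L^2}\le\delta\}$, where $\delta\le1$, this map has norm at most $C(\eps+\delta^2)+\eps\|h\|$ and Lipschitz constant at most $C(\eps+\delta)$. Fix a small constant $\delta$. If $\eps$ is small and $\eps\|h\|\le\delta/4$, then the map has a fixed point $f$. By \eqref{param} and finite speed of propagation, $v:=Y+\G f+\mathcal Rf\in L^4(Q)$ solves
\begin{equation}\label{cone}
v=\G\big(\ind_Q[v^2+2Zv+\wick+\eps\pi_Nh]\big)\qquad\text{on }Q .
\end{equation}

Let $u$ be the solution driven by $\xi+h$. Then $v':=u-Z(\xi)$ also solves \eqref{cone}, for as long as it exists. Suppose that $v=v'$ in $Q$ up to some time. On the next slice of $Q$ of height $\tau$, the energy estimate gives
\[
\|v-v'\|_{L^4}\le C\sqrt\tau\,\|v+v'+2Z\|_{L^4}\|v-v'\|_{L^4}.
\]
So $v=v'$ in $Q$ throughout the lifespan of $u$, and therefore $\xi+h\notin A_Q$. Now \eqref{Borell}, with $D=\delta/(4\eps)$, gives $\P(A_Q)\le2\exp\{-c/\eps^2\}$. We sum over the cones to obtain \eqref{main2}.
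\end{proof}

\begin{proof}[Proof of \eqref{main3}]
Let $t:=y(\lambda^2\log\lambda)^{-1/4}$, so that $\lambda^2t^4=y^4/\log\lambda$ and $t^{-3}=\lambda^{3/2+o(1)}$. If $y^4=c/2$, with $c$ as in \eqref{main2}, then the right side of \eqref{main2} is $\lambda^{-1/2+o(1)}$. If $y^4\ge2C$, with $C$ as in Theorem \ref{th:1}, then $p\ge\lambda^{-1/2}$. In that case \eqref{main1} bounds $\P\{T_N>t\}$ by $2\sqrt\lambda\exp\{-\lambda^{1+o(1)}\}$ for all $N\ge C/t$. Both bounds tend to zero as $\lambda\to\infty$.
\end{proof}

\section{The damped equation}\label{sec:damped}

From now on $\gamma>0$, and $\lambda>0$ is fixed. Besides \eqref{SWE}, we consider its autonomous version,
\begin{equation}\label{Phi}\left[\begin{aligned}
&\partial_t^2u_N+2\gamma\partial_tu_N+(1-\Delta)u_N
=u_N^2-\frac{\lambda^2}{4\gamma}\sum_{|n|\le N}\jb n^{-2}+\lambda\pi_N\xi,\\
&(u_N,\partial_tu_N)|_{t=0}=(u_0,u_1)+\frac{\lambda}{2\sqrt\gamma}\,(\pi_NX_0,\pi_NX_1).
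\end{aligned}\right.\end{equation}
Here $X_0$ is the Gaussian free field with covariance $(1-\Delta)^{-1}$, $X_1$ is spatial white noise, and $X_0$, $X_1$, and $\xi$ are independent. The Gaussian part of the data has the invariant law of the linear equation. Therefore \eqref{Phi} can be realized as \eqref{mild} with $t_0=-\infty$. We define $T_N$ and $T_\infty$ as before.

When $\gamma=1/2$, a constant multiple of $u_N$ solves the hyperbolic $\Phi^3_3$ model with coupling constant $\lambda/\sqrt2$, with the cutoff placed on the noise and the data. Oh, Okamoto, and Tolomeo \cite{OOT} add a non-local taming term to that model. For small coupling and Gibbsian data, they prove that the tamed equation has global solutions almost surely. Without taming the opposite is true, however small the coupling.

\begin{theorem}\label{th:3}
Let $\gamma\in(0,1)$ and $\lambda>0$. For each of \eqref{SWE} and \eqref{Phi}, there are constants $c,C>0$ such that
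\[
\sup_{1\le N\le\infty}\P\{T_N>t\}\le C\e^{-ct}\qquad\text{for all }t>0 .
\]
In particular, $T_\infty<\infty$ almost surely.
\end{theorem}

\begin{proof}
We follow the proof of Theorem \ref{th:1}, with successive times in place of separated points. It suffices to consider $N<\infty$ and $t\ge1$. Let $L:=\lfloor t\rfloor$ and $A:=\{T_N>t\}$.

For $T=1,\dots,L$, apply Proposition \ref{pr:kaplan} in regime (L), with $x_0=0$. We obtain weights $\chi_T$, functions $\phi_T$, and events $\Omega_T$, with a constant $K$ that does not depend on $T$. Extend $\chi_T$ by zero beyond time $T$. By \eqref{chi}, $\sum_T\chi_T\le C$.

Let $h_T:=R\ind_{[T-1,T]\times\T^3}$, where the constant $R$ is so large that
\[
\lambda K^{-1}\iint\chi_Th_T\ge K+1 .
\]
Note that $\pi_Nh_T=h_T$. By \eqref{CM}, the event $B_T:=\Omega_T+h_T$ has probability at least $p:=\frac14\e^{-R^2}$. Let $B_*$ be the event that at least $pL/2$ of the $B_T$ occur. As before, $\P(B_*)\ge p/2$.

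Suppose that $\xi\in B_T$, $h\in H$, and $\xi+h\in A$. At the noise path $\xi-h_T\in\Omega_T$, the solution driven by $\xi+h$ satisfies \eqref{forced} with
\[
F:=\lambda(h_T+\pi_Nh),\qquad V(r):=\lambda\int_{t_0}^0G(r-r')\,\pi_Nh(r')\,\d r'.
\]
By \eqref{Gbound}, $\|V(r)\|_{H^1}\le C\e^{-\gamma r}\|h\|$. Hence \eqref{kaplan} gives
\[
1\le C\iint\chi_T|\pi_Nh|+C\e^{-\gamma T/10}\|h\|.
\]
We square this and use the Cauchy--Schwarz inequality to find that
\[
1\le C\iint\chi_T|\pi_Nh|^2+C\e^{-\gamma T/5}\|h\|^2 .
\]
If $\xi\in B_*$, then we may sum over at least $pL/2$ values of $T$. This yields $pL/2\le C\|h\|^2$. By \eqref{Borell}, $\P(A)\le(2/p)\e^{-cL}$, which proves the theorem.
\end{proof}

\end{document}
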